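# Free actions of the p-adic integers on compact Euclidean neighborhood retracts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the $p$-adic integers act freely on a finite-dimensional compact absolute neighborhood retract. More generally, a metrizable profinite group has such an action with finite-dimensional orbit space if and only if its virtual cohomological dimension is finite. This disproves Ageev's conjecture on Menger compacta and answers Antonyan's question on actions on the Hilbert cube. It also determines which compact metrizable groups violate the Borsuk–Ulam conjecture of Baum, Dąbrowski and Hajac over a finite-dimensional base.

## 1. Introduction

Calow and Matthes [CM] developed the gluing of algebras as a foundation for locally trivial quantum principal bundles. A basic question in that subject is how much of the topology of locally trivial bundles survives for arbitrary free actions. Baum, Dąbrowski and Hajac [BDH] proposed a test in terms of one particular gluing, the join. For ordinary groups their conjecture reads:

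> **(BDH)** If a nontrivial compact group $G$ acts freely on a nonempty compact Hausdorff space $X$, there is no equivariant map $X*G\to X$.

Free actions of compact Lie groups are locally trivial. The difficulty lies in groups such as the $p$-adic integers $\mathbb Z_p$, and it leads to the question behind the Hilbert–Smith conjecture: how regular can a space with a free $\mathbb Z_p$-action be?

Recall that a space is $LC^n$ if small spheres of dimension at most $n$ bound small discs. An $n$-dimensional metrizable space is an absolute neighborhood retract (ANR) if and only if it is $LC^n$. If it is also $n$-connected, it is contractible [Hu, Ch. V]. A Euclidean neighborhood retract (ENR) is a finite-dimensional, locally compact, separable ANR.

### Previous results

* (BDH) holds for groups with torsion (Volovikov; see [Pa]) and for locally trivial bundles [CDT]. Chirvasitu and A. Dąbrowski [CD] recently disproved it, using maps from [CP]. They showed that a nontrivial compact *abelian* group violates it exactly when it is torsion-free and profinite. Their spaces are infinite products, which are neither finite-dimensional nor locally contractible.
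* Dranishnikov [Dr] constructed free actions of every metrizable profinite group on the Menger compacta $\mu^n$. These spaces are $n$-dimensional and $LC^{n-1}$, one degree short of being ANRs.
* Ageev [A1] conjectured that, for free actions of a nontrivial metrizable profinite group, there is no equivariant map $\mu^m\to\mu^n$ with $m>n$. He showed that this would force every free $\mathbb Z_p$-action on a compact ANR to have infinite-dimensional orbit space.
* Antonyan asked in 1999 whether a compact group acting on the Hilbert cube $I^\infty$, with one fixed point and freely elsewhere, must be a Lie group. Van Mill and West [MW, §3] record this as open in October 2026. A free action of a non-Lie group on any compact ANR, even an infinite-dimensional one, would answer it.
* A proof of the Hilbert–Smith conjecture, that $\mathbb Z_p$ cannot act faithfully on a connected finite-dimensional manifold, was announced in [OA]. We do not use it.

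### New results

Write $\operatorname{cd}G$ for the cohomological dimension of a profinite group $G$.

**Theorem A.** *Let $G$ be a metrizable profinite group with $\operatorname{cd}G\le c$, where $c\ge1$. Put $D=2(3c+5)^2+c+2$. Then $G$ acts freely on a compact ANR $X$ with*
$$\dim X\le D,\qquad \dim X/G\le D,$$
*and there is a $G$-invariant map $X\to S^1$ that is a homotopy equivalence.*

Thus every $\mathbb Z_p$ acts freely on a compact ENR of dimension at most $131$, and the Hilbert–Smith statement fails for ENRs. The theorem also applies to nonabelian groups, such as torsion-free compact $p$-adic Lie groups. By the Lefschetz fixed point theorem, $S^1$ cannot be replaced by a point when $G\neq1$. We have not tried to optimize $D$.

**Theorem B.**

1. *A metrizable profinite group acts freely on a nonempty compact ENR with finite-dimensional orbit space if and only if it has an open subgroup of finite cohomological dimension.*
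2. *It acts freely on a contractible ENR with finite-dimensional orbit space if and only if it has finite cohomological dimension.*
3. *A nontrivial compact metrizable group $G$ has a counterexample $X$ to (BDH) with $\dim X/G<\infty$ if and only if $G$ is profinite and $\operatorname{cd}G<\infty$. In that case $X$ can be taken to be a compact ENR.*

**Corollary C.** *Let $G\ne1$ and $D$ be as in Theorem A.*

1. *$G$ acts freely on $S^1\times I^\infty$. It also acts on $I^\infty$ with one fixed point and freely elsewhere. So Antonyan's question has a negative answer.*
2. *For every $m$, every free action on $\mu^m$ with finite-dimensional orbit space, and every free action on $\mu^D$, there is an equivariant map $\mu^m\to\mu^D$. So Ageev's conjecture is false.*

### Idea of the proof

The space $X$ is an inverse limit of complexes, each of which subdivides the previous one up to homotopy. Their cells have the form $P\times S^1\times I^n$, where $n$ is bounded and $P$ is a highly connected $G$-polyhedron. The task is to replace such a cell by cells that are small in every direction, including that of $P$.

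Finite cohomological dimension lets us map a suitable $P$ to a complex of bounded dimension on which a given finite quotient of $G$ acts freely (Lemma 1; for $\mathbb Z_p$ this idea is in [CP, CD]). We then replace the circle by a telescope of null-homotopic maps (Lemma 2), in the manner of Conner–Floyd [CF] and Mather [Ma]. That would solve the problem if $n$ were allowed to grow.

To keep $n$ bounded, we use the Pontryagin–Thom transfer to make the group move the top cells of a cube at no cost in dimension (Lemma 3). In a product of many such cubes, the telescope is needed only over a set of large codimension (Proposition 4).

## 2. Preliminaries

Through Section 6, fix $G$ and $c$ as in Theorem A, and put
$$t=c+1,\qquad b=6t+4,\qquad d=b(3t+2),\qquad D=d+t+1,\qquad N=D+1.$$
This is the same $D$ as before. The letters $U,V$ denote open normal subgroups of $G$. We write $I=[0,1]$, and $J^k=[-1,1]^k$ with the sup norm. Cones $CY$ and suspensions $\Sigma Y=CY/Y$ are unreduced. The group acts trivially on all spheres, balls and cubes.

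A *$G$-polyhedron* is a compact polyhedron with a PL action of a finite quotient of $G$. A pair of $G$-polyhedra has arbitrarily fine invariant triangulations in which the stabilizer of each simplex fixes it pointwise. We use only such triangulations. A space obtained by successively attaching finitely many compact polyhedral pairs is a compact ANR, and the inclusion of each stage is a cofibration.

An *$N$-equivalence* is a map that is bijective on $\pi_0$ and on $\pi_j$ for all $j\le N$ and all base points. This notion, like connectivity and homotopy equivalence, ignores group actions. The $N$-equivalences satisfy two-out-of-three and are closed under finite products. We use two more standard facts about spaces of CW homotopy type.

**(G) Gluing.** A termwise $N$-equivalence between diagrams $Y_1\leftarrow Y_0\to Y_2$ induces an $N$-equivalence of homotopy pushouts. It therefore does so on ordinary pushouts along cofibrations. In particular, the pushout of an $N$-equivalence along a cofibration is an $N$-equivalence.

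Indeed, $N$-equivalences are detected by mapping spaces into targets with no homotopy above degree $N$, and mapping spaces turn homotopy pushouts into homotopy pullbacks.

**(L) Lifting.** Let a finite group $\Gamma$ act freely and simplicially on a complex $K$ of finite dimension. Then $K$ maps equivariantly to every $(\dim K-1)$-connected $\Gamma$-space. If $\dim K\le N$, an equivariant map from $K$ lifts, up to equivariant homotopy, through any equivariant $N$-equivalence. A lift and homotopy given on an invariant subcomplex can be extended. These statements follow by induction over orbits of simplices.

Let $E_r(U)$ be the join of $r+1$ copies of $G/U$. It is an $(r-1)$-connected free $G/U$-complex of dimension $r$. Put
$$T(U)=E_t(U).$$
A *parameter space* is an $N$-connected $G$-polyhedron. A point is a parameter space, and so is a finite product of parameter spaces.

**Lemma 1.** *For all $U$ and $r$ there are $V\subset U$ and a $G$-map $E_r(V)\to T(U)$. In particular, some parameter space maps equivariantly to $T(U)$.*

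*Proof.* This is clear for $r\le t$. Suppose that $r\ge t$ and that we have a $G$-map $E_r(V)\to T(U)$. By (L), the $r$-skeleton of the contractible complex $E(V)=\bigcup_jE_j(V)$ maps equivariantly to $E_r(V)$, and hence to $T(U)$.

The space $T(U)$ is simply connected. The obstruction to extending this map over the $(r+1)$-skeleton, after changing it on the $r$-cells, is a class
$$o\in H^{r+1}(G/V;\pi_rT(U)).$$
The strict cohomological dimension of $G$ is at most $c+1$ [Se, I.3.2]. Thus $H^{r+1}(G;M)=0$ for every discrete module $M$. Continuous cohomology is the direct limit of the cohomology of the finite quotients, so $o$ inflates to zero on some $G/V'$ with $V'\subset V$.

By naturality of the obstruction under $E(V')\to E(V)$, the $(r+1)$-skeleton of $E(V')$ maps equivariantly to $T(U)$. This skeleton contains $E_{r+1}(V')$, which completes the induction. For the last assertion take $r=N+1$. ∎

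A *block* is a pair $P\times(K,K_0)$, where $P$ is a parameter space and $(K,K_0)$ is a pair of $G$-polyhedra. A *round block* is a pair $P\times S^1\times(K,K_0)$. In both cases we call $K$ the *base* and $\dim K$ the *rank*.

A space is *built* from blocks if it is obtained by attaching finitely many blocks in succession along $G$-maps. The ranks may occur in any order. A map from such a space is *basic* if, on each block, it factors through the projection to the base.

## 3. Models for a circle and a cube

**Lemma 2.** *Let $T=T(U)$. There exist*

* *a $G$-space $\Pi$ built from round blocks of rank at most $2t+1$,*
* *basic $G$-maps $\psi:\Pi\to T*T$ and $\theta:\Pi\to S^1$,*
* *a parameter space $P$ and a $G$-map $\sigma:P\times S^1\to\Pi$,*

*such that $\sigma$ is a homotopy equivalence and $\theta\sigma$ is the projection.*

*Proof.* Choose a parameter space $P$ and a $G$-map $\pi:P\to T$. Put
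$$M_0=M_2=P\times S^1\times T,\qquad M_1=M_3=P\times S^1\times T\times T.$$
Consider the cycle $M_0\to M_1\to M_2\to M_3\to M_0$ whose maps are alternately
$$\alpha(\xi,z,u)=(\xi,z,u,\pi(\xi)),\qquad \beta(\xi,z,u,v)=(\xi,1,v).$$
Let $\Pi$ be the union of the four mapping cylinders, and let $\theta$ be the cylinder coordinate in $\mathbb R/4\mathbb Z\cong S^1$. The $M_i$ and the cylinders are round blocks of rank at most $2t+1$, and $\theta$ is basic.

On $M_0$, $M_1$ and the cylinder between them, let $\psi$ be the point $u$ of the first copy of $T$. On $M_2$, $M_3$ and the cylinder between them, let it be the point $u$ of the second copy. On each cylinder of $\beta$, let $\psi$ run along the join segment from $u$, in the copy just used, to $v$ in the other copy. This defines a basic $G$-map.

The cylinder lines through the points $(\xi,1,\pi(\xi))$ and $(\xi,1,\pi(\xi),\pi(\xi))$ close up after one turn. They define an equivariant embedding $\sigma:P\times S^1\to\Pi$ over $S^1$. Since $\beta\alpha(\xi,z,u)=(\xi,1,\pi(\xi))$, pushing all points forward for one full turn deforms the identity of $\Pi$ to a retraction onto the image of $\sigma$. ∎

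**Lemma 3.** *For every $U$ there is an $N$-connected $G$-space $\Lambda$, obtained from $S^{b-1}$ by attaching blocks of rank at most $b-1$ and then one pair*
$$P_1\times F\times S^1\times(J^{b-1},\partial J^{b-1}).$$
*Here $P_1$ is a parameter space and $F$ is a finite $G$-set with a $G$-map $F\to G/U$.*

*Proof.* Put $\Gamma=G/U$ and $T=T(U)$.

*Step 1: a transfer.* Embed $T/\Gamma$ piecewise linearly in $\mathbb R^{2t+1}$, and let $O$ be a compact regular neighborhood. The covering $T\to T/\Gamma$ extends to a $\Gamma$-covering $\mathrm{pr}:\tilde O\to O$, with an equivariant retraction $x\mapsto\bar x$ of $\tilde O$ onto $T$. Let $\mathbb B^k$ denote the closed unit ball, and put
$$M=\tilde O\times\mathbb B^{4t+1},\qquad E=M/\partial M.$$
Using a collar, we identify $E$ with $M\cup C(\partial M)$. It is a connected $G$-polyhedron of dimension $6t+2=b-2$, and $\Gamma$ acts freely off its base point.

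Choose an embedding $j:(T\times T)/\Gamma\to\mathbb R^{4t+1}$. For $u\in T$ define
$$i_u:M\to\mathbb R^{b-2},\qquad i_u(x,y)=\big(\mathrm{pr}(x),\ j[u,\bar x]+\eta y\big).$$
For $1\ne g\in\Gamma$ we have $[u,\bar x]\ne[u,g\bar x]$. By compactness we can therefore fix $\eta>0$ so small that every $i_u$ is an embedding. Note that $i_{gu}(gw)=i_u(w)$ for $w\in M$. Collapsing the complement of $i_u(\operatorname{int}M)$ gives a map
$$a_u:S^{b-2}\to E.$$

The map $\mathrm{pr}\times\mathrm{id}$ provides Euclidean coordinates around $(u,0)\in\operatorname{int}M$. Collapsing the complement of the coordinate ball of a fixed small radius gives a map
$$f_u:E\to S^{b-2}.$$
Both families depend continuously on $u$. They define $G$-maps $T\times S^{b-2}\to E$ and $T\times E\to S^{b-2}$. The composite $f_ua_u$ is the collapse onto an embedded ball, so it has degree $\pm1$.

Choose a parameter space $P$ with a $G$-map to $T$. Write $a_\xi$ and $f_\xi$, for $\xi\in P$, for the induced families.

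*Step 2: splitting $\Sigma E$.* Put
$$Y=S^{b-2}\cup_f(P\times CE).$$
Let $x_0$ be the collapsed point of $S^{b-1}=CS^{b-2}/S^{b-2}$. Form $Y^+$ from $Y$ by attaching $P\times(S^{b-1},x_0)$ along a constant map to a point of $S^{b-2}\subset Y$. Define a $G$-map $w:Y^+\to\Sigma E$ as follows. On $Y$ it forgets $P$ and collapses $S^{b-2}$. On $\{\xi\}\times S^{b-1}$ it is $\Sigma a_\xi$.

Fix $\xi\in P$. By (G), the inclusion of $S^{b-1}\vee\operatorname{Cone}(f_\xi)$ in $Y^+$ is an $N$-equivalence. Since $f_\xi a_\xi$ has degree $\pm1$, the cofibration sequence of $f_\xi$ gives a short exact sequence
$$0\to\tilde H_*(\operatorname{Cone}f_\xi)\to\tilde H_*(\Sigma E)\to\tilde H_*(S^{b-1})\to0,$$
split up to sign by $\Sigma a_\xi$. So the restriction of $w$ to $S^{b-1}\vee\operatorname{Cone}(f_\xi)$ is a homology isomorphism between simply connected spaces. Hence $w$ is an $N$-equivalence. By (G), so is the projection $Y^+\to S^{b-1}\vee Y$.

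*Step 3: coning off.* Choose $V$ acting trivially on $Y^+$ and $E$. Since $t+b-1\le N$, (L) lifts the projection $T(V)\times\Sigma E\to\Sigma E$ through $w$, up to homotopy. Choose a parameter space $P_1$ with a $G$-map to $T(V)$. The composite
$$P_1\times\Sigma E\to T(V)\times\Sigma E\to Y^+$$
is an $N$-equivalence, because following it by $w$ gives a map homotopic to the projection. We thus obtain an equivariant $N$-equivalence $\varphi:P_1\times\Sigma E\to S^{b-1}\vee Y$. Put
$$\Lambda=(S^{b-1}\vee Y)\cup_\varphi(P_1\times C\Sigma E).$$
By (G), $P_1\times C\Sigma E\to\Lambda$ is an $N$-equivalence, so $\Lambda$ is $N$-connected.

All blocks attached to $S^{b-1}$ have rank at most $b-1$, except the last one. Triangulate its base $C\Sigma E$, and attach the $(b-1)$-skeleton first. The group $\Gamma$ acts freely on $C\Sigma E$ off a two-dimensional set. So the set $F$ of $b$-simplices is a free $\Gamma$-set, and it maps equivariantly to $\Gamma$.

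Identify the disjoint union of these simplices equivariantly with $F\times\mathbb B^2\times J^{b-2}$. Attach the block with base $F\times\{0\}\times J^{b-2}$ next. In polar coordinates on $\mathbb B^2$, what remains to be attached is $P_1\times F\times S^1\times[0,1]\times J^{b-2}$, which has the required form. ∎

## 4. Subdividing one cell

A *round complex* of *length* $r$ is a $G$-space with a filtration
$$\emptyset=W^0\subset W^1\subset\dots\subset W^r=W$$
in which each step attaches, along a $G$-map, one *layer*
$$F\times P\times S^1\times(I^n,\partial I^n),\qquad n\le d.$$
The finite $G$-set $F$, the parameter space $P$ and the number $n$ may depend on the layer.

The image of $\{f\}\times P\times S^1\times I^n$ is a *cell*. The part of it outside the earlier layers is the corresponding *open cell*. A *subcomplex* is a closed union of open cells; it need not be invariant. We write $\langle e\rangle$ for the smallest subcomplex containing the cell $e$.

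If a space is built from $k$ round blocks of rank at most $d$, then triangulating the bases makes it a round complex of length at most $k(d+1)$. This bound does not depend on how fine the triangulations are.

**Proposition 4.** *Let $0\le n\le d$, $R=S^1\times I^n$ and $\partial R=S^1\times\partial I^n$. Fix $U$ and a metric on $T(U)\times R$. There is an integer $\ell\geq1$ such that, for every $\delta>0$, there are a round complex $A$ of length at most $\ell$, an invariant subcomplex $\partial A$, and $G$-maps*
$$\lambda:A\to T(U),\qquad\omega:(A,\partial A)\to(R,\partial R)$$
*with the following properties.*

(a) *The maps $\omega:A\to R$ and $\omega:\partial A\to\partial R$ are $N$-equivalences.*

(b) *The image of every cell under $(\lambda,\omega)$ has diameter less than $\delta$.*

*Proof.* Put $m=\lfloor n/b\rfloor$. The function $n-\lfloor n/b\rfloor$ is nondecreasing, so
$$n-m\le d-(3t+2).\tag{1}$$

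Before $\delta$ is given, make the following choices. By Lemma 1, choose $T=T(U_1)$ with a $G$-map
$$T*T*T=E_{3t+2}(U_1)\to T(U).\tag{2}$$
Take $\Pi,\psi,\theta,P,\sigma$ from Lemma 2 for this $T$. If $m>0$, choose also $U_2$ with a $G$-map
$$E_{m-1}(U_2)\to T,\tag{3}$$
and take $\Lambda$ from Lemma 3 for $U_2$. If $m=0$, Step 1 is omitted.

*Step 1: one factor.* Divide $I^b$ into small equal cubes. Let $Q$ be the $(b-1)$-skeleton of this subdivision, with a copy of $\Lambda$ glued along $S^{b-1}$ to the boundary of each small cube. By Tietze's theorem and averaging, the identity of the skeleton extends to an invariant map $\chi:Q\to I^b$ sending each copy of $\Lambda$ into its own cube. By (G), $\chi$ is an $N$-equivalence.

Merge corresponding blocks of the different copies by taking disjoint unions of their bases. Then
$$Q=Z_1\cup(P_1\times F\times S^1\times J^{b-1}),$$
where $F$ maps equivariantly to $G/U_2$. The space $Z_1$ is built from blocks of rank at most $b-1$, beginning with $\partial I^b$ and then the cubical skeleton. The number of blocks does not depend on the size of the small cubes.

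Define $h:Q\to[0,1]$ and $\rho:Q\to Q$ as follows. On $Z_1$, put $h=0$ and $\rho=\mathrm{id}$. On the last piece, with coordinate $y\in J^{b-1}$, put $h=1-|y|$, and let $\rho$ replace $y$ by $y/\max(|y|,\frac12)$.

The straight-line homotopy in $y$ joins the identity to $\rho$. It fixes $Z_1$ and restricts to a deformation retraction of $\{h\le\frac12\}$ onto $Z_1$. A point $x$ with $h(x)>0$ has a label $\operatorname{lab}(x)\in G/U_2$, the image of its $F$-coordinate.

*Step 2: the product.* Put
$$B=Q^m\times I^{n-bm},\qquad Z=Z_1^m\times I^{n-bm}.$$
Let $\partial B$ consist of the points $x=(x_1,\dots,x_m,x')$ with some $x_i\in\partial I^b$ or with $x'\in\partial I^{n-bm}$. Apply $\chi$ and $\rho$ coordinatewise, leaving $x'$ unchanged. By (G) and induction on the number of factors, $\chi:B\to I^n$ and $\chi:\partial B\to\partial I^n$ are $N$-equivalences.

Regard $I^{n-bm}$ as built from two blocks, the first being its boundary. Then $Z$ is built from product blocks of rank at most $n-m$.

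Put $h(x)=\max_i h(x_i)$, with $h=0$ if $m=0$, and put $B^-=\{h\le\frac12\}$. Then $\rho$ is a deformation retraction of $B^-$ onto $Z$, and of $B^-\cap\partial B$ onto $Z\cap\partial B$.

For $h(x)>0$, consider the point of the join $E_{m-1}(U_2)$ whose $i$th entry is $\operatorname{lab}(x_i)$, with weight $h(x_i)/\sum_jh(x_j)$. Let $\kappa(x)\in T$ be its image under (3). This defines a continuous $G$-map $\kappa:\{h>0\}\to T$.

*Step 3: the space $A$.* Write points of $CT$ as $sv$, with $v\in T$ and $s\in I$, the vertex being $s=0$. Define
$$\nu:P\times S^1\times B^-\to CT\times\Pi\times Z,\qquad
\nu(\xi,z,x)=\big(2h(x)\kappa(x),\ \sigma(\xi,z),\ \rho(x)\big).$$
The first coordinate is the vertex when $h(x)=0$. Put
$$A=(CT\times\Pi\times Z)\cup_\nu(P\times S^1\times B).$$
Define $\partial A$ in the same way, with $B$, $B^-$ and $Z$ replaced by their intersections with $\partial B$.

Define $\omega$ on the two parts of $A$ by
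$$\omega(sv,w,x)=(\theta(w),\chi(x)),\qquad \omega(\xi,z,x)=(z,\chi\rho(x)).$$
These formulas are compatible with $\nu$.

Next define a map $A\to T*(T*T)$. On $CT\times\Pi\times Z$ it is
$$(sv,w,x)\mapsto sv+(1-s)\psi(w).$$
On $P\times S^1\times\{h\ge\frac12\}$ it is the point $\kappa(x)$ of the first copy of $T$. The two definitions agree where $h=\frac12$. Composing with (2) gives $\lambda$.

*Step 4: the blocks of $A$.* The space $CT\times\Pi\times Z$ is built from round blocks, with $CT$ counted as part of the base. By (1), their ranks are at most
$$(t+1)+(2t+1)+(n-m)\le d.$$

A point of $B\setminus B^-$ determines a nonempty set $S=\{i:x_i\notin Z_1\}$. For each nonempty $S\subset\{1,\dots,m\}$, put
$$\Omega_S=\{(y_i)\in(J^{b-1})^S:\min_i|y_i|\le\tfrac12\}.$$
Let $\Omega_S^0$ be the subpolyhedron where $\min_i|y_i|=\frac12$ or $\max_i|y_i|=1$. Then $B$ is obtained from $B^-$ by attaching the product pairs
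$$(P_1\times F\times S^1)^S\times(\Omega_S,\Omega_S^0)\times\big(\text{a block of }Z_1^{\,m-|S|}\times I^{n-bm}\big).\tag{4}$$
We attach them in order of increasing $|S|$, and for fixed $S$ in the order of the blocks in the last factor. This order is valid because points with $\min_i|y_i|=\frac12$ lie in $B^-$, while points with some $|y_i|=1$ belong to a smaller $S$.

The rest of $A$ is attached using the products of the pairs (4) with $P\times S^1$. We regard each product as a round block. Its parameter space is the product of all the parameter spaces present. Its distinguished circle is the one belonging to the least $i\in S$. The other $|S|$ circles, including the one in $P\times S^1$, belong to the base. Its rank is therefore at most
$$|S|+m(b-1)+(n-bm)=n-m+|S|\le n\le d.$$

So $A$ is built from round blocks of rank at most $d$, and their number does not depend on the size of the small cubes. This gives the bound $\ell$. Whether a point lies in the closed set $\partial A$ depends only on the block in which it first appears. Hence $\partial A$ is a subcomplex.

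*Step 5: proof of (a).* The map $\nu$ is a homotopy equivalence, because $CT$ is contractible and $\sigma$ and $\rho:B^-\to Z$ are homotopy equivalences. By Step 4, $B^-\subset B$ is a cofibration. So $P\times S^1\times B\to A$ is an $N$-equivalence by (G). Its composite with $\omega$ is homotopic to the $N$-equivalence $(\xi,z,x)\mapsto(z,\chi(x))$. Hence $\omega$ is an $N$-equivalence. The same argument applies to $\partial A$.

*Step 6: proof of (b).* The map $\lambda$ is basic. On $CT\times\Pi\times Z$ this holds because $\psi$ is basic. On the remaining blocks it holds because $\kappa$ depends only on the coordinates in $F^S\times\Omega_S$. The components of $\omega$ in $S^1$ and $I^{n-bm}$ are also basic.

Now consider, on a given block, the component of $\omega$ in the $i$th factor $I^b$. If $x_i$ ranges over a block of the cubical skeleton, this component is basic. Otherwise, over each connected component of the base, $x_i$ stays in one copy of $\Lambda$. The values of this component of $\omega$ then lie in one small cube.

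So (b) holds if we first take the small cubes small enough, and then triangulate the bases finely enough. ∎

## 5. Subdividing a round complex

**Proposition 5.** *Let $W$ be a round complex with a metric, let $\varepsilon>0$, and let $U$ be given. There are a round complex $W'$, a $G$-map $q:W'\to W$, and an assignment $L\mapsto L'$ from subcomplexes of $W$ to subcomplexes of $W'$, with the following properties.*

(i) *The assignment is equivariant, preserves unions, and takes $W$ to $W'$. For each $L$, the map $q$ restricts to an $N$-equivalence $L'\to L$.*

(ii) *For every cell $e$ of $W'$, the set $q(\langle e\rangle)$ has diameter at most $\varepsilon$.*

(iii) *The map $q$ factors equivariantly through a compact metrizable $G$-space $Y$ with $\dim Y\le D$ and $\dim Y/G\le D$, all of whose stabilizers lie in $U$.*

*Proof.* Let $r$ be the length of $W$. We construct $G$-maps $(W^j)'\to Y^j\to W^j$, whose composite $q$ satisfies (i), by induction on $j$. We start with empty spaces.

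Let $\Phi:F\times P\times R\to W^j$ be the characteristic map of the $j$th layer, where $R=S^1\times I^n$. For $f\in F$, let $L_f\subset W^{j-1}$ be the smallest subcomplex containing $\Phi(\{f\}\times P\times\partial R)$.

*Lifting the attaching map.* Choose $V\subset U$ acting trivially on $F$, $P$, $W$ and $(W^{j-1})'$. By (L) there is a $G$-map $\iota:T(V)\to P$. Put
$$\gamma_0=\Phi\circ(1\times\iota\times1):F\times T(V)\times R\to W^j.$$

Let $G_f$ be the stabilizer of $f$. The group $G_f/V$ acts freely on $T(V)\times\partial R$, which has dimension at most $t+d\le N$. Apply (L) to $L_f'\to L_f$ for one $f$ in each orbit, and translate by $G$. This gives a $G$-map
$$\beta:F\times T(V)\times\partial R\to(W^{j-1})'$$
that takes the part indexed by $f$ into $L_f'$. It also gives a $G$-homotopy from the restriction of $\gamma_0$ to $q\beta$ that keeps this part in $L_f$.

Using a collar of $\partial R$, extend it to a $G$-homotopy from $\gamma_0$ to a map $\gamma$ that equals $q\beta$ on the boundary. Throughout this homotopy, the part indexed by $f$ stays in the union of $L_f$ and the cell indexed by $f$.

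*Attaching the new cells.* Apply Proposition 4 to $n$ and $V$, and let $\ell_j$ be the resulting bound on the length. Write
$$\zeta=1\times(\lambda,\omega):F\times A\to F\times T(V)\times R.$$
By uniform continuity of $\gamma$, we can choose $\delta$ so that every cell of $F\times A$ has image under $\gamma\zeta$ of diameter at most
$$\varepsilon/(2r\ell_j).\tag{5}$$

Obtain $(W^j)'$ from $(W^{j-1})'$ by attaching $F\times(A,\partial A)$ along $\beta\zeta$. This adds at most $\ell_j$ layers. Obtain $Y^j$ from $Y^{j-1}$ by attaching $F\times T(V)\times(R,\partial R)$ along the composite of $\beta$ with $(W^{j-1})'\to Y^{j-1}$. Extend the two maps by $\zeta$ and $\gamma$.

*Proof of (i).* A subcomplex $L\subset W^j$ consists of a subcomplex $L_0\subset W^{j-1}$ and the cells indexed by some $F_0\subset F$. Put $L'=L_0'\cup(F_0\times A)$. This is a subcomplex, because $L_f\subset L_0$ for $f\in F_0$. The assignment is equivariant and preserves unions.

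The restriction of $q$ to $L'$ factors as
$$L_0'\cup_{\beta\zeta}(F_0\times A)\ \longrightarrow\ L_0\cup_{q\beta\zeta}(F_0\times A)\ \longrightarrow\ L.$$
The first map is an $N$-equivalence by (G). The second is induced by the map of pairs $\gamma\zeta:F_0\times(A,\partial A)\to(L,L_0)$.

Whether a map of pairs induces an $N$-equivalence in this way depends only on its homotopy class. To see this, attach $F_0\times A\times I$ to $L_0$ along a homotopy, and deform the result onto either end.

We may therefore replace $\gamma$ by $\gamma_0$. The second map is then induced by
$$(\iota\lambda,\omega):(A,\partial A)\to P\times(R,\partial R).$$
This is an $N$-equivalence on both members of the pair, by Proposition 4(a) and the connectivity of $P$. Now (G) proves (i) and completes the induction.

*Proof of (ii).* Every point of $\langle e\rangle$ is reached by a chain of cells that starts with $e$, in which each cell meets the next and the layers strictly decrease. Such a chain has at most $\ell_j$ cells from step $j$. By (5), the diameters of the $q$-images of its cells sum to at most $\varepsilon/2$. This proves (ii).

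*Proof of (iii).* Take $Y=Y^r$. Both $Y$ and $Y/G$ are obtained by attaching finitely many polyhedral pairs of dimension at most $t+1+d=D$. The countable sum theorem gives the dimension bounds. Each point of $Y$ lies in one of the invariant sets $F\times T(V)\times(R\setminus\partial R)$, so its stabilizer lies in $V\subset U$. ∎

**Lemma 6.** *Let $q:W'\to W$ satisfy (i). Let $\varrho$ be a continuous pseudometric on $W$ in which every $\langle e\rangle$ has diameter at most $\varepsilon>0$. Let $j\le N$, and let $\varphi:I^j\to W$ and $\varphi':\partial I^j\to W'$ satisfy $q\varphi'=\varphi|_{\partial I^j}$. Then $\varphi'$ extends over $I^j$ with $\varrho(q\varphi',\varphi)\le3\varepsilon$.*

*Proof.* Triangulate $I^j$ so that $\varphi(\tau)$ has diameter at most $\varepsilon$ for each simplex $\tau$. Let $L(\tau)$ be the union of those $\langle e\rangle$ that meet $\varphi(\tau)$. This subcomplex contains $\varphi(\tau)$, has diameter at most $3\varepsilon$, and increases with $\tau$.

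If $x\in\tau\cap\partial I^j$, then $\varphi'(x)\in\langle e\rangle'$ for some cell $e$ of $W$, since the assignment preserves unions. Then $\varphi(x)\in\langle e\rangle$, and so $\varphi'(x)\in L(\tau)'$.

Now use (L) for the $N$-equivalences $L(\tau)'\to L(\tau)$, by induction over the simplices. We obtain an extension $\varphi'$ with $\varphi'(\tau)\subset L(\tau)'$, together with a homotopy $q\varphi'\simeq\varphi$ relative to $\partial I^j$ that keeps each $\tau$ in $L(\tau)$. The estimate follows. ∎

## 6. Proof of Theorem A

Choose open normal subgroups $U_i$ with trivial intersection. Let $W_1=S^1$, a round complex with one cell. Give it the arc-length metric $\varrho_1$ of total length $2\pi$.

Given $(W_i,\varrho_i)$, apply Proposition 5 with $\varepsilon=2^{-i}$ and $U=U_i$. This yields
$$q_i:W_{i+1}\to Y_i\to W_i.$$
Choose a metric $\varrho_{i+1}$ on $W_{i+1}$ for which $q_i$ is $1$-Lipschitz. Put
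$$X=\varprojlim W_i=\varprojlim Y_i,$$
with projections $p_i:X\to W_i$.

The space $X$ is nonempty, compact and metrizable, and $G$ acts continuously on it. Every stabilizer lies in all the $U_i$, so the action is free. Since $G$ is compact, $X/G=\varprojlim Y_i/G$. An inverse limit of compacta of dimension at most $D$ has dimension at most $D$. Hence $\dim X\le D$ and $\dim X/G\le D$.

**Extension property.** *Let $j\le N$ and $f:\partial I^j\to X$. If $\varphi:I^j\to W_{i+1}$ extends $p_{i+1}f$, then $f$ has an extension $\bar f:I^j\to X$ with*
$$\varrho_i(p_i\bar f,q_i\varphi)\le6\cdot2^{-i}.\tag{6}$$

To prove this, put $\varphi_{i+1}=\varphi$. Suppose that $\varphi_{k+1}:I^j\to W_{k+1}$ extends $p_{k+1}f$. Apply Lemma 6 to $q_{k+1}$ and the pseudometric $\varrho_k(q_k\,\cdot\,,q_k\,\cdot\,)$ on $W_{k+1}$. By Proposition 5(ii), we obtain an extension $\varphi_{k+2}$ of $p_{k+2}f$ with
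$$\varrho_k(q_kq_{k+1}\varphi_{k+2},\ q_k\varphi_{k+1})\le3\cdot2^{-k}.$$
The bonding maps are $1$-Lipschitz, so the projections of the $\varphi_k$ to any fixed $W_l$ converge uniformly. The limits are compatible and define $\bar f$. Summing the errors gives (6).

**$X$ is an ANR.** Let $x\in X$. The sets
$$O(i,\eta)=\{y:\varrho_i(p_iy,p_ix)<\eta\}$$
form a neighborhood basis at $x$, and they decrease as $i$ increases. Given one of them, increase $i$ until $6\cdot2^{-i}<\eta/2$.

Since $W_{i+1}$ is an ANR, $p_{i+1}x$ has a neighborhood $O'$ that contracts in the ball of radius $\eta/2$ about $p_{i+1}x$. By the extension property, every map $\partial I^j\to p_{i+1}^{-1}(O')$ with $j\le N$ extends to a map $I^j\to O(i,\eta)$. Since $N=D+1$, this says that $X$ is $LC^D$. As $\dim X\le D$, it is an ANR.

**The homotopy type.** Let $1\le j\le N$ and $f:\partial I^j\to X$, and suppose that $\varphi_1:I^j\to S^1$ extends $p_1f$. By (L), $p_2f$ has an extension $\varphi$ with $q_1\varphi\simeq\varphi_1$ relative to the boundary. By (6), $f$ has an extension $\bar f$ with $p_1\bar f$ within $3<\pi$ of $q_1\varphi$. Hence $p_1\bar f\simeq\varphi_1$ relative to the boundary.

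It follows that $X$ is path connected and that $p_1$ induces isomorphisms on $\pi_j$ for $j\le D$. The covering space
$$\tilde X=X\times_{S^1}\mathbb R$$
is therefore a $D$-connected ANR of dimension at most $D$, so it is contractible. Hence the invariant map $p_1$ is a homotopy equivalence. ∎

The group $G$ acts freely on $\tilde X$ through the first factor. The orbit space $\tilde X/G$ is a covering space of $X/G$, so it too has dimension at most $D$.

## 7. Proofs of Theorem B and Corollary C

We need two lemmas about an arbitrary metrizable profinite group $G$. The first is a form of Ageev's universality theorem [A1].

**Lemma 7.** *Let $G$ act freely on a compact metrizable space $K$ with $\dim K/G\le n$. Let $Y$ be a locally compact, separable, metrizable $G$-space that is $(n-1)$-connected and $LC^{n-1}$. Then there is a $G$-map $K\to Y$.*

*Proof.* We use the following case of Michael's selection theorem [Mi, Theorem 1.2]. An open continuous surjection from a completely metrizable space onto a compactum of dimension at most $n$ has a section, provided that its fibers are $(n-1)$-connected and form an equi-$LC^{n-1}$ family.

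The map $(K\times Y)/G\to K/G$ is open, its domain is completely metrizable, and its fibers are copies of $Y$. A point $[k,y]$ has a neighborhood basis consisting of images of products $O\times O'$ of the following kind. The sets $O\ni k$ and $O'\ni y$ are open and invariant under a common open subgroup $H$, and $gO\cap O=\emptyset$ for $g\notin H$.

For $k'\in O$, such a neighborhood meets the fiber over $[k']$ exactly in $\{[k',y']:y'\in O'\}$. Since $Y$ is $LC^{n-1}$, the fibers are equi-$LC^{n-1}$. So there is a section. The preimage of its image in $K\times Y$ is compact, and is the graph of a $G$-map. ∎

**Lemma 8.** *Let $G$ act freely on a compact Hausdorff space $K$ with $\dim K/G\le n$. If there is a $G$-map from the $(n+2)$-fold join $G^{*(n+2)}$ to $K$, then $\operatorname{cd}G\le n$.*

*Proof.* It suffices to show that $H^{n+1}(G;M)=0$ for every finite module $M$. Any class is inflated from some $\alpha\in H^{n+1}(G/U;M)$, where $U$ acts trivially on $M$.

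Since $\dim K/G\le n$, the principal bundle $K/U\to K/G$ is trivialized by $n+1$ open sets. A partition of unity gives a $G$-map $K\to E_n(U)$. Thus we have a $G$-map
$$G^{*(n+2)}=\varprojlim_V E_{n+1}(V)\longrightarrow E_n(U).$$

The target is an equivariant neighborhood retract in a finite-dimensional representation. Approximate the map, as a map into this representation, by one that factors through a finite stage. Then average and retract. This gives a $G$-map $E_{n+1}(V)\to E_n(U)$ for some $V\subset U$.

The class $\alpha$ vanishes on the $n$-dimensional complex $E_n(U)/G$. By uniqueness of classifying maps, its inflation to $G/V$ vanishes on $E_{n+1}(V)/G$. Since $E_{n+1}(V)$ is $n$-connected, the map
$$H^{n+1}(G/V;M)\to H^{n+1}(E_{n+1}(V)/G;M)$$
is injective. So the inflation of $\alpha$ is zero. ∎

We also use a standard observation. If $f:K\to K'$ is a $G$-map of compact spaces and $f_s$ is a homotopy from $f$ to a constant, then
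$$(1-s)x+sg\ \longmapsto\ g\,f_s(g^{-1}x)\tag{7}$$
is a $G$-map $K*G\to K'$.

**Proof of Theorem B(1).** If an open subgroup $H$ has finite cohomological dimension, let $X$ be the $H$-space of Theorem A. Then $G\times_HX$ is a finite disjoint union of copies of $X$. The group $G$ acts freely on it, with orbit space $X/H$.

Conversely, let $G$ act freely on an ENR $X$ with $\dim X/G\le n$, and let $x\in X$. Every neighborhood of $x$ contains a compact neighborhood that is invariant under some open subgroup. By local contractibility, we can thus choose compact neighborhoods
$$K_0\subset K_1\subset\dots\subset K_{n+1}$$
of $x$, all invariant under one open subgroup $H$, with each inclusion null-homotopic.

Starting with the orbit map $H\to K_0$, repeated use of (7) gives an $H$-map $H^{*(n+2)}\to K_{n+1}$. The map $X/H\to X/G$ is a finite covering, so $\dim K_{n+1}/H\le n$. By Lemma 8, $\operatorname{cd}H\le n$. ∎

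**Proof of Theorem B(2).** If $\operatorname{cd}G<\infty$, use $\tilde X$ from Section 6. Conversely, in a contractible $G$-space every compact invariant set contracts inside a larger compact invariant set. So the preceding argument applies with $H=G$, starting from one orbit. ∎

**Proof of Theorem B(3).** Let $G$ be profinite with $\operatorname{cd}G<\infty$, and take $X$ from Theorem A. Lemma 7 gives a $G$-map $X\to\tilde X$. Its composite with the covering $\tilde X\to X$ is a null-homotopic $G$-map $X\to X$. By (7) there is a $G$-map $X*G\to X$.

Conversely, let $X$ be a counterexample for $G$ with $\dim X/G\le n$. It is also a counterexample for every nontrivial closed subgroup of $G$. If $G$ were not profinite, it would contain a nontrivial closed connected abelian subgroup, namely a maximal pro-torus of its identity component. But (BDH) holds for such groups, by the theorem of [CD] quoted in the introduction. So $G$ is profinite.

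Starting from an orbit and iterating the map $X*G\to X$ gives a $G$-map $G^{*(n+2)}\to X$. By Lemma 8, $\operatorname{cd}G\le n$. ∎

**Proof of Corollary C.** Take $X$ from Theorem A.

(1) By Edwards' theorem, the product of a compact ANR with $I^\infty$ is a Hilbert cube manifold. By Chapman's theorem, compact Hilbert cube manifolds of the same simple homotopy type are homeomorphic. Both results are in [Ch]. Since $X\simeq S^1$ and the Whitehead group of $\mathbb Z$ vanishes,
$$X\times I^\infty\cong S^1\times I^\infty.$$
The group acts freely through the first factor on the left.

For the second action we follow [MW, §3]. The cone $CX$ is a compact absolute retract. A countably infinite product of nondegenerate compact absolute retracts is a Hilbert cube, by theorems of West and Edwards (see [MW, §1]). The diagonal action on $(CX)^{\mathbb N}$ fixes the sequence of cone points and is free elsewhere.

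(2) Since $\tilde X$ is a contractible ENR, Lemma 7 gives a $G$-map $\mu^m\to\tilde X$. Since $\mu^D$ is $(D-1)$-connected and $LC^{D-1}$, and $\dim X/G\le D$, it also gives a $G$-map $X\to\mu^D$. The required map is the composite
$$\mu^m\to\tilde X\to X\to\mu^D.$$
Free actions with $\dim\mu^m/G=m$ exist for every $m$ ([Dr, A2]; see also the introduction of [CDT]). Any $m>D$ therefore contradicts Ageev's conjecture. ∎
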